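\documentclass[11pt]{article}

\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{introtheorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\eps{\varepsilon}
\DeclareMathOperator\mult{mult}
\DeclareMathOperator\Num{Num}

\begin{document}

\title{On the irrationality of Seshadri constants\\ of bielliptic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Seshadri constants on abelian surfaces are always rational. We show that this
fails for their \'etale quotients, the bielliptic surfaces. Our first result
determines the Seshadri constant at a very general point for every ample line
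bundle $L$ on a very general bielliptic surface whose canonical bundle has
order two. It is the minimum of $\sqrt{L^2}$ and the degrees of $L$ on the
fibers of the two elliptic fibrations. On a single surface these numbers
generate all real quadratic fields. Our second result applies to all
bielliptic surfaces: the Seshadri constants at very general points are all
integers for exactly one of the seven types.
\end{abstract}


\section{Introduction}

Let $S$ be a smooth complex projective surface and $L$ an ample line bundle on
$S$. The \emph{Seshadri constant} of $L$ at $x\in S$ is
\[
   \eps(L,x)=\inf_C\ \frac{L\cdot C}{\mult_x C}\,,
\]
where $C$ runs through the irreducible curves containing $x$. It is at most
$\sqrt{L^2}$. As a function of $x$ it takes its largest value at very general
points, and this value is denoted by $\eps(L,1)$.

On abelian surfaces all Seshadri constants are rational, by a theorem of Bauer
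and Szemberg \cite{BS}. Much less is known about \emph{bielliptic} (or
\emph{hyperelliptic}) surfaces. These are \'etale quotients $(E\times F)/G$ of
products of two elliptic curves. They fall into seven types, and they carry two
elliptic fibrations, whose general fibers we denote by $A$ and $B$. Farnik
\cite{Farnik} found lower bounds for their Seshadri constants and some exact
values. Hanumanthu and Roy \cite{HR} showed that the \emph{least} Seshadri
constant $\inf_x\eps(L,x)$ is rational for six of the types. They also proved
that $\eps(L,1)\ge 0.93\sqrt{L^2}$ unless $\eps(L,1)$ is the degree of a
fiber. This leaves open what the value of $\eps(L,1)$ is, and even whether it
is always rational.

Irrational Seshadri constants were not known on any surface until very
recently. The first example, on a blow-up of the plane, is due to Laface and
Ugaglia \cite{LU}, and further ones are given in \cite{MMSZ,Rollenske}. We show
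that they also occur on bielliptic surfaces. This is a consequence of a
formula for the types $1$ and $2$, where $G=\Z/2$ and $G=\Z/2\times\Z/2$,
respectively. These are the types for which the canonical bundle has order
two, and the only ones in which both $E$ and $F$ have moduli.

\begin{introtheorem}\label{thm:formula}
Let $S=(E\times F)/G$ be a bielliptic surface of type $1$ or $2$. In the case
of type $2$, assume that $j(E)$ and $j(F)$ are algebraically independent
over~$\Q$. Then for every ample line bundle $L$ on $S$,
\[
   \eps(L,1)=\min\bigl\{\,L\cdot A,\ L\cdot B,\ \sqrt{L^2}\,\bigr\}\,.
\]
\end{introtheorem}

For type $1$ the formula is elementary and the square root is superfluous, so
the substance of the theorem lies in type $2$. There the ample class of
self-intersection $2$ has
\[
   \eps(L,1)=\sqrt2\,,
\]
and every real quadratic field is generated by a Seshadri constant on $S$
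(Example~\ref{ex:irrational}). The theorem also implies that the blow-up of $S$
at a very general point contains just three negative curves
(Prop.~\ref{prop:negative}).

On the five remaining types the curve $F$ is rigid. Our proof degenerates both
$E$ and $F$, and we do not determine $\eps(L,1)$ in those cases. The question
of integrality, however, can be answered without any restriction on the
surface:

\begin{introtheorem}\label{thm:integer}
For a bielliptic surface $S$, the following statements are equivalent:
\begin{itemize}
\item[\rm(i)] $\eps(L,1)\in\Z$ for all ample line bundles $L$.
\item[\rm(ii)] $\eps(L,1)=\min\{L\cdot A,\,L\cdot B\}$ for all ample line
   bundles $L$.
\item[\rm(iii)] $S$ is of type $1$.
\end{itemize}
\end{introtheorem}

To prove Theorem~\ref{thm:formula} we bound the multiplicities of theta
functions. We let $E$ and $F$ degenerate while the point moves off to infinity,
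at relative speeds that depend on the real number $\sqrt{L^2}$. In the limit the
theta functions become Laurent polynomials with exponents in a kite. A
reflection of $S$ and a non-monomial substitution turn the kite into a triangle,
from which the sharp bound can be read off. The description of limits of theta
functions by nearest lattice points is familiar from degenerations of abelian
varieties \cite{AN}, and bounding multiplicities row by row in a diagram of
exponents is in the spirit of Dumnicki's method \cite{Dumnicki}. A degeneration
to Laurent monomials is also used in the elementary proof \cite{Elem} of
Nagata's inequality, which followed the solution of Nagata's conjecture in
\cite{OpenAI}.


\section{Background}

We collect here the facts about bielliptic surfaces and Seshadri constants that
enter the proofs. General references are \cite{Serrano} and
\cite[Chapt.~5]{Laz}.

\paragraph{\it Bielliptic surfaces.}
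A bielliptic surface is a quotient $S=(E\times F)/G$, where $G$ is a finite
group of translations of $E$ that acts faithfully on $F$ with
$F/G\simeq\mathbb P^1$. For the types $1,\dots,7$ the group $G$ is,
respectively,
\[
   \Z/2,\quad \Z/2\times\Z/2,\quad \Z/4,\quad \Z/4\times\Z/2,\quad
   \Z/3,\quad \Z/3\times\Z/3,\quad \Z/6\,.
\]
The non-multiple fibers $A$ of $S\to F/G$ are isomorphic images of curves
$E\times\{\mathrm{pt}\}$, and the fibers $B$ of $S\to E/G$ are isomorphic
images of curves $\{\mathrm{pt}\}\times F$. Their classes form a basis of
$\Num(S)\otimes\Q$, with $A^2=B^2=0$ and $A\cdot B=|G|$. Hence every line bundle
$L$ satisfies
\begin{equation}\label{eq:class}
   L\equiv\frac{(L\cdot B)\,A+(L\cdot A)\,B}{|G|}
   \qquad\mbox{and}\qquad
   L^2=\frac{2\,(L\cdot A)(L\cdot B)}{|G|}\,.
\end{equation}
It is ample if and only if $L\cdot A$ and $L\cdot B$ are positive. In
particular, an irreducible curve is ample unless it is contained in a fiber.

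For type $2$ we have $G=E[2]$. One non-zero element $e\in G$ acts on $F$ as the
translation by a point $f$ of order two. The other two act as $y\mapsto-y$ and
$y\mapsto f-y$, and they change roles when the origin of $F$ is moved to a point
$f'$ with $2f'=f$. Thus $S$ is determined by the pairs $(E,e)$ and $(F,f)$. For
this type, $\frac12A$ and $\frac12B$ form a basis of $\Num(S)$
\cite[Thm.~1.4]{Serrano}.

\paragraph{\it Very general points.}
Seshadri constants depend only on the numerical class of $L$ and are homogeneous
in $L$. If $\pi$ is the blow-up of $x$, with exceptional curve $Z$, then
$\eps(L,x)$ is the largest $t$ for which $\pi^*L-tZ$ is nef. One has
$\eps(L,x)\le\eps(L,1)$ for every $x$, and equality holds for all $L$
simultaneously when $x$ lies outside a countable union of proper closed subsets
(see \cite[Example~5.1.11]{Laz}).

By a result of Xu \cite[Lemma~1]{Xu}, the members $C$ of a non-trivial family
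of irreducible curves, each having a point of multiplicity at least $m\ge2$,
satisfy
\begin{equation}\label{eq:xu}
   C^2\ge m(m-1)+1\,.
\end{equation}
Pointed curves on $S$ form countably many families, and a very general point
occurs only in those families whose marked points are dense in $S$. Therefore
\eqref{eq:xu} holds for every irreducible curve with multiplicity $m\ge2$ at a
very general point.

\paragraph{\it Submaximal curves.}
Suppose that $C$ is an ample irreducible curve with multiplicity $m$ at $x$, and
that $C^2<m^2$. Any other irreducible curve $C'$ satisfies
$C\cdot C'\ge m\cdot\mult_xC'$, so
\begin{equation}\label{eq:own}
   \eps(\mathcal O_S(C),x)=\frac{C^2}{m}
\end{equation}
(cf.\ \cite[Prop.~1.2]{BSch}). To exclude such curves we will use the following
standard criterion.

\begin{lemma}\label{lem:maximal}
Let $L$ be an ample line bundle on $S$ and $x\in S$. Assume that
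$\mult_xD\le n\sqrt{L^2}$ for all $n\ge1$ and all $D\in|nL|$. Then
$\eps(L,x)=\sqrt{L^2}$.
\end{lemma}

\begin{proof}
The class $N=\pi^*L-\sqrt{L^2}\,Z$ has $N^2=0$. Suppose that $N\cdot C<0$ for
some curve $C$ on the blow-up. For small $\delta>0$ the class $N-\delta C$ has
positive square and positive intersection with $\pi^*L$, so it is big. Then $N$
is big as well, and so is $\pi^*L-tZ$ for some rational number $t>\sqrt{L^2}$.
An effective multiple of this divisor contradicts the assumption.
\end{proof}


\section{Integrality at very general points}

This section contains the proof of Theorem~\ref{thm:integer}. We begin with
type $1$, where it suffices to intersect with the two fibers, as is done in
\cite{Farnik,HR}.

\begin{proposition}\label{prop:type-one}
Let $S$ be of type $1$, and let $x$ be a point that does not lie on a multiple
fiber. Then for every ample line bundle $L$,
\[
   \eps(L,x)=\min\{L\cdot A,\,L\cdot B\}\le\sqrt{L^2}\,.
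\]
\end{proposition}

\begin{proof}
The two fibers through $x$ are smooth, and they have degrees $L\cdot A$ and
$L\cdot B$. Every other irreducible curve $C$ through $x$ has intersection
number at least $\mult_xC$ with each of them. Since $|G|=2$, equation
\eqref{eq:class} gives
\[
   \frac{L\cdot C}{\mult_xC}\ge\frac{L\cdot A+L\cdot B}2
   \ge\min\{L\cdot A,\,L\cdot B\}\,.
\]
The last inequality of the proposition follows from
$L^2=(L\cdot A)(L\cdot B)$.
\end{proof}

For the converse we test integrality on the line bundle defined by a submaximal
curve. This device was used for abelian surfaces by Bauer, Grimm and Schmidt
\cite[Proof of Thm.~2]{BGS}.

\begin{proof}[Proof of Theorem~\ref{thm:integer}]
By Prop.~\ref{prop:type-one}, (iii) implies (ii), and clearly (ii) implies (i).
Let now $S$ be of a type other than $1$, so that $|G|\in\{3,4,6,8,9\}$. We have
to find a Seshadri constant that is not an integer. Take
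$L=\mathcal O_S(A+B)$ if $|G|\ne8$, and $L=\mathcal O_S(A+2B)$ if $|G|=8$. The
intersection numbers are as follows:
\begin{center}
\begin{tabular}{c|ccccc}
$|G|$ & $3$ & $4$ & $6$ & $8$ & $9$\\ \hline
$\min\{L\cdot A,\,L\cdot B\}$ & $3$ & $4$ & $6$ & $8$ & $9$\\
$L^2$ & $6$ & $8$ & $12$ & $32$ & $18$
\end{tabular}
\end{center}
In each case $\sqrt{L^2}$ is irrational and smaller than both fiber degrees. If
$\eps(L,1)=\sqrt{L^2}$, we are done. Otherwise there is, for very general $x$,
an irreducible curve $C$ with $L\cdot C<m\sqrt{L^2}$, where $m=\mult_xC$. This
curve is not a fiber, hence it is ample. The Hodge index theorem gives
$0<C^2<m^2$, and in particular $m\ge2$. From \eqref{eq:xu} and \eqref{eq:own} we
get
\[
   m-1<\frac{C^2}m=\eps(\mathcal O_S(C),1)<m\,,
\]
so (i) fails for the line bundle $\mathcal O_S(C)$.
\end{proof}


\section{Bielliptic surfaces of type 2}

We now turn to Theorem~\ref{thm:formula}. It will be convenient to write the
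surfaces as quotients of the torus $T=\C^*\times\C^*$. Let
$H=\{\sigma\in\C\mid\operatorname{Re}\sigma>0\}$. For $\sigma,\tau\in H$, let
$\Gamma$ be the group of automorphisms of the variety $T$ generated by
\[
   g_1(z,w)=(e^{-\sigma}z,\,w^{-1}),\qquad
   g_2(z,w)=(z,\,e^{-\tau}w),\qquad
   g_3(z,w)=(-z,-w)\,.
\]
The quotient of $T$ by the normal subgroup $\langle g_1^2,g_2\rangle$ is the
product of the elliptic curves
\[
   E=\C^*/e^{2\sigma\Z}\qquad\mbox{and}\qquad F=\C^*/e^{\tau\Z}\,.
\]
On $E$, the maps $g_1$ and $g_3$ induce the translations by two distinct points
of order two. On $F$ they induce the inversion and the translation by a point of
order two. So $\Gamma$ acts freely, and $S_{\sigma,\tau}=T/\Gamma$ is a
bielliptic surface of type $2$.

For positive integers $a$ and $b$ with $a$ even, let $V(a,b)$ be the space of
holomorphic functions $\theta$ on $T$ such that
\begin{equation}\label{eq:theta}
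   \theta\circ g_1=e^{a\sigma/2}z^{-a}\,\theta,\qquad
   \theta\circ g_2=e^{b\tau}w^{-2b}\,\theta,\qquad
   \theta\circ g_3=\theta\,.
\end{equation}
Note that $V(a,b)\cdot V(a',b')\subset V(a+a',b+b')$. We denote by $V^+(a,b)$
the subspace of functions that satisfy in addition
$\theta(z^{-1},w)=\theta(z,w)$.

To describe these spaces, consider the lattice
\[
   M=\{(j,k)\in\Z^2\mid j+k\mbox{ is even}\}
\]
and the group $\Pi$ generated by the three maps
\[
   (j,k)\mapsto(j+a,-k),\qquad (j,k)\mapsto(j,k+2b),\qquad
   (j,k)\mapsto(-j,k)\,.
\]
As $a$ is even, $\Pi$ acts on $M$, and it has finitely many orbits.

\begin{proposition}\label{prop:theta}
\begin{itemize}
\item[\rm(i)] The space $V(a,b)$ is stable under the substitution
$z\mapsto z^{-1}$. A basis of $V^+(a,b)$ is given by the series
\[
   \theta_O(z,w)=\sum_{(j,k)\in O}
   \exp\Bigl(-\frac{\sigma j^2}{2a}-\frac{\tau k^2}{4b}\Bigr)\,z^jw^k\,,
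\]
where $O$ runs through the orbits of $\Pi$ in $M$.
\item[\rm(ii)] There is a line bundle $L_{a,b}$ on $S_{\sigma,\tau}$ with
\[
   L_{a,b}\cdot A=2a,\qquad L_{a,b}\cdot B=2b,\qquad L_{a,b}^2=2ab\,,
\]
such that for every $n\ge1$ the pullback to $T$ of any divisor in $|nL_{a,b}|$
is the divisor of a function in $V(na,nb)$.
\end{itemize}
\end{proposition}

\begin{proof}
Write the Laurent expansion of a holomorphic function on $T$ as
\[
   \theta=\sum_{(j,k)\in\Z^2}c(j,k)
   \exp\Bigl(-\frac{\sigma j^2}{2a}-\frac{\tau k^2}{4b}\Bigr)\,z^jw^k\,.
\]
Comparing coefficients, we find that the three equations \eqref{eq:theta} say
\[
   c(j+a,-k)=c(j,k),\qquad c(j,k+2b)=c(j,k),\qquad c=0\mbox{ outside }M\,.
\]
These conditions are preserved when $c(j,k)$ is replaced by $c(-j,k)$. They also
force $c$ to be bounded, so every solution $c$ defines a convergent series. This
proves (i).

For (ii), choose a non-zero $\theta_0\in V(a,b)$. Its divisor is
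$\Gamma$-invariant and hence the pullback of a divisor $D_0$ on
$S_{\sigma,\tau}$. Let $L_{a,b}$ be the associated line bundle. Under $g_1^2$
and $g_2$ the function $\theta_0$ is multiplied by constant multiples of
$z^{-2a}$ and $w^{-2b}$, respectively. So the pullback of $L_{a,b}$ to
$E\times F$ has degree $2a$ on $E$ and degree $2b$ on $F$. Together with
\eqref{eq:class} this gives the intersection numbers. Finally, a divisor
$nD_0+\operatorname{div}(\varphi)$ in $|nL_{a,b}|$ pulls back to the divisor of
$\varphi\,\theta_0^n\in V(na,nb)$.
\end{proof}

The main step is the following bound on multiplicities.

\begin{proposition}\label{prop:bound}
Let $a$ and $b$ be positive integers with $a$ even and $b/2\le a<2b$. Let
$\Sigma(a,b)$ be the set of all $(\sigma,\tau,\xi)\in H\times H\times\C$ for
which some non-zero function in $V^+(a,b)$ has multiplicity greater than
$\sqrt{2ab}$ at the point $(1,e^\xi)$. Then $\Sigma(a,b)$ is a proper closed
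analytic subset of $H\times H\times\C$.
\end{proposition}

\begin{proof}
Put $m=\sqrt{2ab}$. Consider the matrix that has one column for each orbit $O$,
consisting of the Taylor coefficients of order at most $m$ of the function
$\theta_O(z,e^\xi w)$ at $(z,w)=(1,1)$. Its entries are holomorphic in
$(\sigma,\tau,\xi)$, and $\Sigma(a,b)$ is the locus where the columns are
linearly dependent. So $\Sigma(a,b)$ is a closed analytic subset, and it is
enough to find one point outside of it.

Define real numbers
\[
   \kappa=b-m+\frac a2=\frac12\bigl(\sqrt{2b}-\sqrt a\,\bigr)^2
   \qquad\mbox{and}\qquad
   \lambda=\frac{4\kappa(b-\kappa)}{a^2}\,.
\]
From $a<2b$ we get $\kappa>0$ and $m>a$. Hence $b-\kappa=m-a/2>0$, and
$\lambda>0$. We will show that the point
\[
   (\sigma,\tau,\xi)=(2a\lambda t,\ 4bt,\ 2\kappa t)
\]
lies outside $\Sigma(a,b)$ for large real $t$. For these parameters we have
\[
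   \theta_O(z,e^\xi w)=e^{t\kappa^2}\sum_{(j,k)\in O}e^{-tQ(j,k)}z^jw^k\,,
   \qquad\mbox{where }\ Q(j,k)=\lambda j^2+(k-\kappa)^2\,.
\]
Let $Q_O$ be the minimum of $Q$ on $O$. By dominated convergence, the function
$e^{t(Q_O-\kappa^2)}\,\theta_O(z,e^\xi w)$ tends for $t\to\infty$, locally
uniformly on $T$, to the non-zero Laurent polynomial
\[
   f_O=\sum_{(j,k)\in O,\ Q(j,k)=Q_O}z^jw^k\,.
\]
The polynomials $f_O$ are invariant under $z\mapsto z^{-1}$. They are linearly
independent, because different orbits are disjoint.

Next we locate their exponents. Let $(j,k)$ be an exponent of $f_O$ with
$j\ge0$. The points $(j-a,-k)$ and $(j-a,2b-k)$ also belong to $O$, so $Q$ is at
least $Q(j,k)$ at both of them. Written out, this says
\[
   \lambda(2aj-a^2)\le4\kappa k
   \qquad\mbox{and}\qquad
   \lambda(2aj-a^2)\le4(b-\kappa)(b-k)\,.
\]
By our choice of $\lambda$, these inequalities are equivalent to
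\[
   (b-\kappa)\Bigl(\frac{2j}a-1\Bigr)\ \le\ k\ \le\
   b-\kappa\Bigl(\frac{2j}a-1\Bigr)\,.
\]
Together with $j\ge0$ they define the triangle with vertices $(0,\kappa-b)$,
$(0,\kappa+b)$ and $(a,b-\kappa)$. This is the triangle $\Delta$ of
Lemma~\ref{lem:kite} below.

According to that lemma, no non-trivial linear combination of the $f_O$ has
multiplicity greater than $m$ at $(1,1)$. In other words, after rescaling its
columns, our matrix converges to a matrix with linearly independent columns. Its
own columns are therefore independent for large $t$.
\end{proof}

\begin{lemma}\label{lem:kite}
Let $a$ and $b$ be positive integers with $b/2\le a<2b$, and put $m=\sqrt{2ab}$.
Let $\Delta\subset\R^2$ be the closed triangle with vertices
\[
   \bigl(0,\ \tfrac a2-m\bigr),\qquad \bigl(0,\ \tfrac a2-m+2b\bigr),\qquad
   \bigl(a,\ m-\tfrac a2\bigr)\,,
\]
and let $W$ be the vector space spanned by the Laurent polynomials
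$(z^j+z^{-j})w^k$ with $(j,k)\in\Delta\cap M$. Then every non-zero $f\in W$
satisfies $\mult_{(1,1)}f\le m$.
\end{lemma}

\begin{proof}
We first change the basis of $W$. Regard the two sides of $\Delta$ that meet in
the third vertex as graphs of functions of $j$. The lower one has slope
$(2m-a)/a>1$, and the upper one has slope $(2m-a-2b)/a<0$. Consequently,
\begin{equation}\label{eq:closed}
   (j,k)\in\Delta\mbox{ and }j\ge1
   \quad\Longrightarrow\quad
   (j-1,k)\in\Delta\ \mbox{ and }\ (j-1,k-1)\in\Delta\,.
\end{equation}
For $(j,k)\in\Delta\cap M$ consider the Laurent polynomial
\[
   p_{j,k}=(z+z^{-1}-w^{-1})^j\,w^k\,.
\]
It is invariant under $z\mapsto z^{-1}$. Its monomials are of the form
$z^{\pm i}w^{k-l}$ with $i,l\ge0$, where $i+l\le j$ and
$i+l\equiv j\pmod 2$. By \eqref{eq:closed}, all these pairs $(i,k-l)$ lie in
$\Delta\cap M$. So $p_{j,k}\in W$. The term of highest degree in $z$ of
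$p_{j,k}$ is $z^jw^k$. Hence the $p_{j,k}$ are linearly independent, and as
their number equals $\dim W$, they form a basis of $W$.

Now put
\[
   u=\frac{z+z^{-1}-w^{-1}}{w}\qquad\mbox{and}\qquad v=w^2\,.
\]
Then $p_{j,k}=u^jv^n$, where $n=(j+k)/2$ is an integer. The map
$(j,k)\mapsto(j,n)$ takes $\Delta$ to the triangle $\Delta'$ with vertices
\[
   (0,n_0),\qquad(0,n_0+b),\qquad(a,n_0+m),
   \qquad\mbox{where }\ n_0=\frac a4-\frac m2\,.
\]
So we can write
\[
   f=\sum_nP_n(u)\,v^n\,,
\]
where the polynomial $P_n$ involves only powers $u^j$ with $(j,n)\in\Delta'$.

For real $n\in[n_0,n_0+m]$, let $\ell(n)$ be the length of the interval
$\{j\in\R\mid(j,n)\in\Delta'\}$. The hypothesis $b/2\le a$ means that $b\le m$.
Thus $\ell$ increases linearly from $0$ to $ab/m=m/2$ on $[n_0,n_0+b]$, and if
$b<m$ it decreases linearly to $0$ on $[n_0+b,n_0+m]$. It follows that for
$0\le r\le m/2$,
\begin{equation}\label{eq:level}
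   \{n\mid\ell(n)\ge r\}\ \mbox{ is an interval of length }\ m-2r\,.
\end{equation}
A non-zero $P_n$ is a power of $u$ times a polynomial of degree at most
$\ell(n)$. It therefore vanishes at $u=1$ to order at most $\ell(n)$. Let $r$ be
the smallest of the vanishing orders of the $P_n$ at $u=1$, and expand
\[
   f=(u-1)^r\,h(v)+\mbox{terms with higher powers of }u-1\,.
\]
Here $h$ is a non-zero Laurent polynomial, and each of its exponents $n$
satisfies $\ell(n)\ge r$. By \eqref{eq:level}, the vanishing order $s$ of $h$ at
$v=1$ is at most $m-2r$. We have thus found a term $(u-1)^r(v-1)^s$ with
$2r+s\le m$ that occurs with non-zero coefficient in the expansion of $f$ as a
power series in $u-1$ and $v-1$.

Finally, observe that
\[
   u-1=-\frac{(w-z)(w-z^{-1})}{w^2}\,.
\]
In the local coordinates $\zeta=z-1$ and $\omega=w-1$, the initial forms of
$u-1$ and $v-1$ are therefore $\zeta^2-\omega^2$ and $2\omega$. These forms are
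algebraically independent, so the initial forms of different products
$(u-1)^{r'}(v-1)^{s'}$ cannot cancel. Hence $\mult_{(1,1)}f$ is the least value
of $2r'+s'$ among the products that occur in $f$, and this is at most
$2r+s\le m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
Type $1$ is covered by Prop.~\ref{prop:type-one}, so we consider type $2$. The
inequality ``$\le$'' is clear. Since $\eps(L,1)\ge\eps(L,x)$ for all $x$, it
suffices to find one point $x\in S$ such that
\begin{equation}\label{eq:goal}
   \eps(L,x)\ge\min\bigl\{L\cdot A,\ L\cdot B,\ \sqrt{L^2}\bigr\}
   \qquad\mbox{for all ample }L\,.
\end{equation}

We first do this for one particular surface. On $H\times H\times\C$, the
invariants $j(E)$ and $j(F)$ are non-constant holomorphic functions of $\sigma$
and of $\tau$, respectively. So each non-trivial polynomial relation between
them defines a proper analytic subset. By Prop.~\ref{prop:bound} and Baire's
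theorem, there is a point $(\sigma,\tau,\xi)$ that lies in none of the sets
$\Sigma(a,b)$ and for which $j(E)$ and $j(F)$ are algebraically independent over
$\Q$. Let $x\in S_{\sigma,\tau}$ be the image of $(1,e^\xi)$.

Let $a$ be even with $b/2\le a<2b$, and let $D\in|nL_{a,b}|$. By
Prop.~\ref{prop:theta}, the pullback of $D$ is the divisor of some
$\theta\in V(na,nb)$, and the product $\theta(z,w)\,\theta(z^{-1},w)$ is a
non-zero element of $V^+(2na,2nb)$. The reflection $z\mapsto z^{-1}$ fixes
$(1,e^\xi)$, so this product has multiplicity $2\mult_xD$ there. As
$(\sigma,\tau,\xi)\notin\Sigma(2na,2nb)$, we conclude that
$\mult_xD\le n\sqrt{2ab}$. Lemma~\ref{lem:maximal} now gives
$\eps(L_{a,b},x)=\sqrt{2ab}$. By homogeneity, and because the nef cone of the
blow-up is closed, it follows for all ample $\Q$-classes $L$ that
\[
   \eps(L,x)=\sqrt{L^2}
   \qquad\mbox{whenever}\quad \frac12\le\frac{L\cdot A}{L\cdot B}\le2\,.
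\]
If $L\cdot A>2\,L\cdot B$, write $L\equiv L'+cB$ with $c>0$ and
$L'\cdot A=2\,L'\cdot B=2\,L\cdot B$. As $B$ is nef, we get from
\eqref{eq:class} that
\[
   \eps(L,x)\ge\eps(L',x)=\sqrt{L'^2}=L\cdot B\,.
\]
In the same way, $\eps(L,x)\ge L\cdot A$ if $L\cdot B>2\,L\cdot A$. This proves
\eqref{eq:goal} for $S_{\sigma,\tau}$.

It remains to pass to an arbitrary surface $S$ as in the theorem. Recall that
$S$ is determined by two elliptic curves, each with a point of order two. If
$j\ne1728$, such a pair can be written as the curve $Y^2=X^3+X^2+cX$ with the
point $(0,0)$, and $j$ is a rational function of $c$ with rational coefficients.
So each of the surfaces $S$ and $S_{\sigma,\tau}$ is given by two algebraically
independent parameters $c$. There is a field automorphism of $\C$ taking one
pair of parameters to the other. It induces an isomorphism of abstract schemes
between the two surfaces, which preserves the two fibrations, intersection
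numbers and multiplicities. Hence \eqref{eq:goal} holds at a point of $S$.
\end{proof}

We conclude with two consequences. The first one answers the rationality
question.

\begin{example}\label{ex:irrational}
Let $S$ be a surface of type $2$ as in Theorem~\ref{thm:formula}. The ample
classes on $S$ are $L\equiv\frac12(bA+aB)$ with positive integers $a$ and $b$,
and the theorem says
\[
   \eps(L,1)=\min\bigl\{2a,\ 2b,\ \sqrt{2ab}\,\bigr\}\,.
\]
For $a=b=1$ this is $\sqrt2$. More generally, let $d$ be a positive integer.
Choose a rational number $r>0$ with $1\le dr^2\le4$, and write $dr^2/2=a/b$.
Then $\eps(L,1)=\sqrt{2ab}=br\sqrt d$. So every real quadratic field is
generated by a Seshadri constant at one and the same point of $S$.
\end{example}

The second consequence concerns the curves on the blow-up.

\begin{proposition}\label{prop:negative}
Let $S$ be as in Theorem~\ref{thm:formula}, and let $x\in S$ be a very general
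point. The only irreducible curves of negative self-intersection on the blow-up
of $S$ at $x$ are the exceptional curve and the proper transforms of the two
fibers through~$x$.
\end{proposition}

\begin{proof}
Any further negative curve would be the proper transform of an ample irreducible
curve $C\subset S$ with $C^2<m^2$, where $m=\mult_xC$. By \eqref{eq:own} we
would have $\eps(\mathcal O_S(C),1)=C^2/m$. This number is smaller than
$\sqrt{C^2}$. It is also smaller than $m$, whereas $C\cdot A\ge m$ and
$C\cdot B\ge m$. This contradicts Theorem~\ref{thm:formula}.
\end{proof}


\end{document}
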